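\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\pslr}{\mathrm{PSL}_2\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Degenerations of branched hyperbolic structures]{Degenerations of branched hyperbolic structures: movements of branch points and Bowditch's question}
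\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Branched hyperbolic structures, movements of branch points, simple closed curves, holonomy, mapping class group.}

\begin{abstract}
We prove that a representation of the fundamental group of a closed oriented surface of genus $g\geq 2$ into $\pslr$ is Fuchsian as soon as it sends every essential simple closed curve to a hyperbolic element. This answers Bowditch's question for closed surfaces, in every genus and for every representation. For $g\geq 3$ we deduce an explicit criterion for a mapping class group orbit to be dense in its component of the character variety. The main tool is a movement of branch points along the nodal arcs of a harmonic function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$ and let $G=\pslr$. This paper concerns the representations $\pi_1(S)\to G$ which are not Fuchsian, i.e.\ not discrete and faithful, and the geometric structures which realize them. By a theorem of Goldman \cite{Go88}, the components of the space of representations are labelled by the Euler number $e$, with $|e|\leq 2g-2$, and the Fuchsian representations are those with $|e|=2g-2$. We write $\mathcal X_e$ for the manifold of conjugacy classes of non-elementary representations of Euler number $e$.

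The relevant structures are the branched hyperbolic ones, that is, the branched projective structures which develop into the upper half-plane. A structure with $k$ branch points has Euler number $\pm(2g-2-k)$, and its branch points can be moved without changing the holonomy (see \cite{Ta94,CDF14}). Francaviglia and Ruffoni computed in \cite{FR} the infinitesimal effect of such a movement on the underlying Riemann surface. Here we study the global effect: how far the movements carry the surface in moduli space, and what this forces on the holonomy.

The motivation is a question asked by Bowditch in 1998 (see \cite[Question C]{Bo98}): does every non-Fuchsian representation send some essential \emph{simple} closed curve to a non-hyperbolic element? March\'e and Wolff gave a positive answer in genus two \cite{MW16,MW19}. They also showed that a positive answer implies Goldman's conjecture \cite{Go06} that the mapping class group acts ergodically on the non-extremal components.

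In higher genus several cases are known. For discrete representations the question is a form of the simple loop theorem of Gabai \cite{Ga85}, and it is settled in \cite{SL23}. Bobb, Farre and Smillie treated representations close to those with non-compact solvable image \cite{BFS26}. Lin proved in \cite{Li26} that any counterexample is the holonomy of a branched hyperbolic structure, which settles the case $e=0$. Building on this, Wan showed in \cite{Wa26} that counterexamples have measure zero when $0<|e|\leq g-1$. For punctured surfaces the answer is negative, by work of Yang \cite{Ya16} and Ryu \cite{Ry25}. Our main result answers the question for all closed oriented surfaces (see Theorem \ref{thm_main} below).

\begin{theorem}\label{intro1}
Let $g\geq 2$. If $\rho:\pi_1(S)\to\pslr$ sends every essential simple closed curve to a hyperbolic element, then $\rho$ is Fuchsian.
\end{theorem}

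Goldman's conjecture follows by the criterion of March\'e and Wolff (see Corollary \ref{cor_erg}). Since Theorem \ref{intro1} has no exceptional set, it also gives information about individual orbits, which ergodicity cannot do (see Theorem \ref{thm_dense} below).

\begin{theorem}\label{intro2}
Let $g\geq 3$. Suppose that $\rho:\pi_1(S)\to\pslr$ sends no essential simple closed curve to a parabolic element or to an element of finite order, the identity included. Then either $\rho$ is Fuchsian, or its mapping class group orbit is dense in $\mathcal X_{e(\rho)}$.
\end{theorem}

For instance, every faithful non-Fuchsian representation without parabolics has a dense orbit. The geometric fact behind both theorems is the following (see Theorem \ref{thm_closed} below).

\begin{theorem}\label{intro3}
A non-empty family of branched hyperbolic structures on $S$, each having at least one branch point, cannot be both stable under movements of branch points and compact modulo the mapping class group.
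\end{theorem}

To see why, let $\omega$ be a holomorphic 1-form. The contraction formula of \cite{FR}, applied to $\omega^2$, shows that moving a simple branch point $p$ changes the Hodge norm of the class $[\re\omega]$ to first order, unless $\omega(p)=0$. We use a finite version of this computation, valid at branch points of any order: the norm can always be decreased, unless $\omega$ is pulled back by the developing map. On a compact family, however, the norms of integral classes attain a minimum. The finite movement is modelled on the cut-and-paste argument by which Osserman \cite{Os70} removed true branch points of area-minimizing surfaces. Hass \cite{Ha87} used minimal surfaces in a related way for simple loops in Seifert manifolds, and Grushevsky and Krichever \cite{GK09} used differentials with real periods to bound complete families of curves.

The rest of the proof of Theorem \ref{intro1} deals with degenerations. We start from a minimizing sequence for the energy of harmonic maps, as Deroin and Tholozan do in \cite{DT26}, and pinch as many curves as possible. All the branching is then hidden in collapsed pairs of pants. Pushing punctures around the surface shows that one of these pairs of pants splits a cusp in two. A variant of Theorem \ref{intro3}, with logarithmic potentials in place of integral classes, then pinches one more curve, which is a contradiction. We do not use the results of \cite{Li26,Wa26,DT26,SL23}.

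Section \ref{sec_prelim} fixes the notation and recalls a compactness statement. Section \ref{sec_moves} introduces the movements and proves Theorem \ref{intro3}. Section \ref{sec_short} contains the algebraic facts about short curves. Theorem \ref{intro1} is proved in Section \ref{sec_main}, and Theorem \ref{intro2} in Section \ref{sec_mcg}.

\section{Preliminaries}\label{sec_prelim}

Besides $S$ we consider connected oriented surfaces $\Sigma$ of finite type with $\chi(\Sigma)<0$. The boundary curves of a subsurface are also regarded as punctures of its interior. A \emph{simple curve} is a simple closed curve which is not null-homotopic; it may be peripheral. A \emph{change of marking} is the action of a mapping class which fixes each puncture. We pass to subsequences without changing notation. When the representation is clear, a loop and its image are denoted by the same letter.

\subsection{Isometries and simple curves}
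The group $G$ acts on the upper half-plane $\HH$. The identity does not count as elliptic, and non-elliptic elements are represented by matrices of positive trace. We write $\ell(h)$ for the translation length of $h$, and we put $N=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $u_t=1+tN$. A parabolic element is \emph{positive} if it is conjugate in $G$ to $u_1$. The product of two positive parabolics has trace at most $2$, with equality exactly when they have the same fixed point.

For a matrix $h=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ consider the quadratic form $Q_h(\xi)=\det(h\xi,\xi)$ on $\RR^2$ and the polynomial
$$p_h(x)=Q_h(x,1)=B+(A-D)x-Cx^2.$$
For $h\in G$ the roots of $p_h$ are the fixed points of $h$, and we measure displacement by
$$\delta_h(z)=2\sinh\frac{d(z,hz)}2=\frac{|p_h(z)|}{\im z}.$$
If $h$ is hyperbolic, then $\delta_h(z)=2\sinh(\ell(h)/2)\cosh d(z,\mathrm{axis}(h))$.

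A \emph{frame at $z$} is an isometry of $\HH$, possibly reversing the orientation, which takes $z$ to $i$. To work in a frame is to conjugate by it. If $h$ is non-elliptic and $\delta_h(z)\leq 1$, then $|h-1|$ is comparable to $\delta_h(z)$ in any frame at $z$. Passing to a frame at $z'$ multiplies $|h-1|$ by $O(e^{d(z,z')})$.

\begin{definition}
A representation $\pi_1(\Sigma)\to G$ is \emph{totally hyperbolic} if all simple curves have hyperbolic image, and \emph{admissible} if no simple curve has elliptic image. It is \emph{reducible} if it fixes a point of $\partial\HH$.
\end{definition}

Limits of admissible representations are admissible. We shall need two known results.

\begin{theorem}[\cite{Go03}; see also {\cite[\S 2]{MW16}}]\label{thm_handle}
If $a,b$ are standard generators for a one-holed torus, then every totally hyperbolic representation satisfies $\tr[a,b]\notin[-2,18]$.
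\end{theorem}

\begin{theorem}[\cite{DT16,GKW15}]\label{thm_dom}
If $\rho:\pi_1(S)\to G$ is not Fuchsian, there are a Fuchsian representation $j$ and a $(j,\rho)$-equivariant map $\HH\to\HH$ with Lipschitz constant less than $1$.
\end{theorem}

\subsection{Branched hyperbolic structures}
\begin{definition}
A \emph{branched structure} on $\Sigma$ consists of a complex structure of finite type and a holomorphic or antiholomorphic map $f:\widetilde\Sigma\to\HH$. The map is required to be equivariant under a representation, the \emph{holonomy}, which sends no peripheral loop to an elliptic element. We allow the \emph{trivial} structures, for which $f$ is constant and the holonomy is trivial. The \emph{area} is that of the metric pulled back by $f$.
\end{definition}

When discussing a single non-trivial structure we assume that $f$ is holomorphic, as we may after a reflection. By the Schwarz lemma a peripheral loop has translation length zero, so there are two kinds of puncture.

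If the holonomy of the loop is trivial, then $f$ extends across the puncture, and we call it \emph{removable}. Otherwise we normalize the holonomy to be $u_{\pm1}$. Then $e^{2\pi if}$ is bounded, non-vanishing and of winding number $\pm1$ on a punctured disk. Hence the sign is $+$ for the counterclockwise loop, and $e^{2\pi if}$ is a local coordinate. We call such a puncture a \emph{cusp}, and we call $y=\im f$, in this normalization, its \emph{height function}.

By Gauss--Bonnet the area of a non-trivial structure is $2\pi(|\chi(\Sigma)|-k)$. Here $k$ is the total branching order on $\Sigma$ plus the sum of the local degrees of $f$ at the removable punctures. The structure is \emph{Fuchsian} if $k=0$, i.e.\ if it is a complete hyperbolic metric of finite area. Notice that $k>0$ forces $|\chi(\Sigma)|\geq2$.

\begin{example}\label{ex_split}
Take a Fuchsian structure, a cusp with holonomy $u_1$, a number $t\in(0,1)$ and a large height $y$. Cut the cusp along the vertical rays starting at $iy$ and at $t+iy$, and close up each of the two resulting strips. The new structure has the same area and one simple branch point. The old cusp is replaced by two cusps, with holonomies $u_t$ and $u_{1-t}$. We call this a \emph{splitting} of the cusp.
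\end{example}

\subsection{Degenerating sequences}
We normalize the energy as $\frac12\int|df|^2$, so that it is equal to the area for branched structures.

\begin{lemma}\label{lem_limit}
Let $X_n$ be Riemann surfaces of finite type marked by $\Sigma$, and let $f_n:\widetilde X_n\to\HH$ be harmonic maps, equivariant under admissible representations. Suppose that the energies are bounded and that the Hopf differentials tend to $0$ in $L^1$. After passing to a subsequence and changing the markings, there are a multicurve $\Lambda\subset\Sigma$ and a branched structure on each component $Y$ of $\Sigma\setminus\Lambda$, with the following properties.
\begin{enumerate}
\item Up to elements of $G$ depending on $n$ and $Y$, the complex structures and the maps converge smoothly on compact subsets of $Y$, and the holonomies converge on $\pi_1(Y)$.
\item The total area of the limit is at most the lower limit of the energies.
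\item If $X_n$ leaves every compact subset of moduli space, then $\Lambda\neq\varnothing$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a limit of $X_n$ in the Deligne--Mumford compactification, and let $\Lambda$ be the set of pinched curves. The interior gradient estimate for harmonic maps into $\HH$ bounds $df_n$ on compact subsets of $Y$. Normalize $f_n$ at a base point of $\widetilde Y$. Then the holonomies are bounded on $\pi_1(Y)$, and the maps subconverge to an equivariant harmonic map. Its Hopf differential vanishes, so it is holomorphic or antiholomorphic. If it is constant, its holonomy is trivial, because $\pi_1(Y)$ is generated by simple loops and none of them is elliptic. Statement (2) is Fatou's lemma.
\end{proof}

If $\Lambda=\varnothing$ we say that the sequence \emph{converges}. A family of branched structures is \emph{compact} if every sequence in it has a subsequence which converges, after changes of marking, to a member of the family.

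\begin{remark}\label{rmk_punct}
Let the $f_n$ be holomorphic. Near a cusp of the limit at which no curve is pinched, the coordinates $e^{2\pi if_n}$ converge uniformly by the maximum principle. So no branch point escapes into that cusp. Similarly, if a convergent sequence has a puncture which is removable for all $n$, the extended maps converge uniformly near it.
\end{remark}

\section{Movements of branch points and harmonic functions}\label{sec_moves}

\subsection{Moving along nodal arcs}
Near a branch point choose a coordinate in which $f(z)=z^\nu$ in the disk model of $\HH$, and put $\zeta=e^{2\pi i/\nu}$.

\begin{definition}
Let $\beta$ be a short smooth arc starting at $0$, along which $|z|$ increases. Cut the surface along $\beta$ and $\zeta\beta$, and glue the left side of each arc to the right side of the other, matching $z$ with $\zeta z$. We call this a \emph{movement of branch points}. A family of structures is \emph{saturated} if it is stable under all movements.
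\end{definition}

The surgery replaces a disk by a disk, and $f$ descends to the new surface. So the holonomy, the area and the neighborhoods of the punctures are unchanged. The order of the old branch point drops by one, and a simple branch point appears at the common end of the two arcs. This surgery goes back to \cite{Ta94,CDF14}; for $\nu=2$ it is the deformation studied in \cite{FR}.

\begin{lemma}\label{lem_move}
Let $u$ be a real harmonic function near a branch point.
\begin{enumerate}
\item If $u(\zeta z)\equiv u(z)$, then after any movement $u$ descends to a harmonic function.
\item Otherwise there is a movement after which $u$ descends to a continuous, piecewise smooth function which has the same Dirichlet integral and is not harmonic.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case $u$ is the composition of $f$ with a harmonic function, and this remains true after the movement.

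In the second case $u(\zeta z)-u(z)$ is a non-zero harmonic function vanishing at $0$. Its zero set therefore contains a smooth arc $\beta$ starting at $0$. Move along a short piece of $\beta$. The values of $u$ match along the new seams, so $u$ descends, and its Dirichlet integral is unchanged. In a chart around an interior point of a seam, the new function is $u(z)$ on one side and $u(\zeta z)$ on the other. If it were harmonic, these two functions would coincide.
\end{proof}

\subsection{Compact families}
\begin{theorem}\label{thm_closed}
On a closed surface $\Sigma$ there is no non-empty compact saturated family of non-trivial branched structures, each having a branch point.
\end{theorem}
\begin{proof}
Let $\K$ be such a family, and let $\sigma\in\K$ have developing map $f$ and holonomy $\rho$. By compactness of $\Sigma$ there is $r>0$ with the following property: every $x\in\widetilde\Sigma$ has a neighborhood on which $f$ is a power map, possibly of degree one, onto a disk containing $B(f(x),r)$. In particular $f$ is onto, so $\rho(\pi_1(\Sigma))$ acts coboundedly on $\HH$.

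Let $V(\sigma)\subset H^1(\Sigma,\RR)$ consist of the classes of the forms $f^*\eta_0$, where $\eta_0$ is a $\rho$-invariant harmonic 1-form on $\HH$. This subspace depends only on $\rho$. It is proper, because the forms $f^*\eta_0$ vanish at the branch points, whereas the canonical system has no base point.

We claim that \emph{if $\alpha\notin V(\sigma)$, then some movement strictly decreases the Hodge norm of $\alpha$}. Let $u$ be a primitive on $\widetilde\Sigma$ of the harmonic form representing $\alpha$. Suppose that case (2) of Lemma \ref{lem_move} occurs at some branch point. On the new surface we get a closed form in the class $\alpha$ which has the same $L^2$ norm and is not harmonic, so the Hodge norm has dropped.

Otherwise, near every $x\in\widetilde\Sigma$ we have $u=\varphi_x\circ f$ for a harmonic germ $\varphi_x$ at $f(x)$. This germ extends to $B(f(x),r)$, and at every point of this ball the germ of the extension is again of the form $\varphi_{x'}$. Hence $\varphi_x$ can be continued along every path in $\HH$, and it defines a harmonic function $\varphi$ on $\HH$ with $u=\varphi\circ f$. The form $d\varphi$ is $\rho$-invariant, so $\alpha\in V(\sigma)$. This proves the claim.

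Suppose that $V(\sigma)=0$ for all $\sigma\in\K$. By compactness, the Hodge norm attains a minimum over all $\sigma\in\K$ and all non-zero integral classes. This contradicts the claim.

So the holonomy group $\Gamma$ of some member of $\K$ preserves a non-zero holomorphic 1-form $\omega_0$ on $\HH$. Then $\Gamma$ is discrete. Indeed, suppose that its closure contains the flow of a vector field $v\neq 0$. By Cartan's formula $\omega_0(v)$ is a non-zero constant, so $\Gamma$ preserves $v$. But the centralizer of a one-parameter subgroup does not act coboundedly.

Thus $\Gamma$ is a cocompact lattice. Let $\K_0\subset\K$ consist of the structures whose holonomy group is conjugate to $\Gamma$. Along a convergent sequence in $\K_0$ the holonomies take finitely many values up to conjugacy, because $\Gamma$ is discrete and cocompact. So $\K_0$ is compact and saturated, and $V$ is constant along a subsequence of any convergent sequence, limit included. The Hodge norm therefore attains a minimum over the pairs $(\sigma,\alpha)$ with $\sigma\in\K_0$ and $\alpha\notin V(\sigma)$ integral. This again contradicts the claim.
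\end{proof}

In the presence of cusps the argument is simpler.

\begin{lemma}\label{lem_cusp}
On a punctured surface there is no non-empty compact saturated family of structures which have a branch point and all of whose punctures are cusps.
\end{lemma}
\begin{proof}
Fix a puncture. By Remark \ref{rmk_punct} there is $T$ such that $\{y\geq T\}$ is a standard unbranched cusp neighborhood for every member of the family. The distance from the horocycle $\{y=T\}$ to the set of branch points is continuous on the family, so it has a positive minimum. Moving the nearest branch point along a shortest path to the horocycle decreases it.
\end{proof}

\section{Representations with short boundary curves}\label{sec_short}

\subsection{Pushing a puncture}\label{sec_push}
Let $c$ be a loop around a puncture of $\Sigma$, and let $\widehat\Sigma$ be obtained by filling in that puncture. For $w\in\pi_1(\widehat\Sigma)$, pushing the puncture around a suitable loop gives a mapping class, and an automorphism $\phi_w$ of $\pi_1(\Sigma)$. This automorphism induces the identity on $\pi_1(\widehat\Sigma)$, and it sends $c$ to $\tilde wc\tilde w^{-1}$, where $\tilde w$ is a lift of $w$.

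Each element $\phi_w(x)x^{-1}$ is a product of conjugates of $c^{\pm1}$. Hence, on a fixed generating set and for $\rho$ in a fixed compact set,
\begin{equation}\label{eq_drift}
|\rho\circ\phi_w-\rho|\leq K_w\,|\rho(c)-1|.
\end{equation}

\begin{proposition}\label{prop_push}
Let $\rho_n$ be admissible representations of $\pi_1(\Sigma)$ converging to a representation $\rho_\infty$ which kills $c$ and induces the holonomy of a Fuchsian structure on $\widehat\Sigma$. Suppose that $\rho_n(c)=1+s_n(v+o(1))$, where $s_n\to0^+$ and $0\neq v\in\mathfrak{sl}_2\RR$.
\begin{enumerate}
\item Let $d$ be a loop around another puncture, such that $cd$ is simple and $\rho_\infty(d)$ is a positive parabolic. Then $Q_v\leq0$, and $v$ is conjugate in $G$ to $-N$.
\item If $\widehat\Sigma$ is closed, then $\rho_n(c)$ is hyperbolic for only finitely many $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
We identify $\pi_1(\widehat\Sigma)$ with its image $\Gamma\subset G$. Replacing $\rho_n$ by $\rho_n\circ\phi_w$ preserves the hypotheses and the limit, and it replaces $v$ by $wvw^{-1}$. Notice that $\det v\leq0$, since $\rho_n(c)$ is not elliptic.

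(1) It is enough to prove that $Q_v\leq0$. If not, choose a hyperbolic $w\in\Gamma$ at whose repelling fixed point $Q_v$ is positive. Conjugate so that $w=\mathrm{diag}(\mu,\mu^{-1})$ with $\mu>1$; the entry $B$ of $v$ is then positive. Since $\Gamma$ is discrete, $\rho_\infty(d)$ does not fix $\infty$. So we can choose $\kappa>0$ such that the parabolic matrices in the cone
$$\max(|A-D|,|C|)\leq\kappa B$$
have their fixed points outside a neighborhood of that of $\rho_\infty(d)$.

Conjugation by $w$ multiplies $B$, $A-D$, $C$ by $\mu^2$, $1$, $\mu^{-2}$ respectively. After applying a fixed power of $\phi_w$, we may thus assume that $\rho_n(c)$ lies in the cone. As long as the representation stays in a small neighborhood of $\rho_\infty$, each further application of $\phi_w$ keeps the image of $c$ in the cone and multiplies its entry $B$ by a factor in $[\mu,\mu^3]$. Fix a small $\varepsilon>0$, and iterate until $B\geq\varepsilon$ for the first time. By \eqref{eq_drift} and a geometric series, the representation moves by $O(\varepsilon)$ in total, so it never leaves the neighborhood.

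Letting $n\to\infty$, we get an admissible representation within $O(\varepsilon)$ of $\rho_\infty$. Pushing does not change the traces of $c$ and $d$, so in the limit both are equal to $2$. Hence $c$ and $d$ are sent to positive parabolics with distinct fixed points, and $\tr(cd)<2$. Since $\tr(cd)=2+O(\varepsilon)$, the simple curve $cd$ is elliptic, a contradiction.

(2) Suppose that all the $\rho_n(c)$ are hyperbolic. By Hedlund's theorem \cite{He36}, every orbit of the cocompact lattice $\Gamma$ in $(\RR^2\setminus0)/\pm1$ is dense. In particular every non-zero nilpotent matrix has arbitrarily small $\Gamma$-conjugates. By compactness there are a finite set $F\subset\Gamma$ and an open conical neighborhood $U$ of the non-zero nilpotent matrices with the following property. If $\rho$ is near $\rho_\infty$ and the traceless part $X$ of $\rho(c)$ lies in $U$, then some $\phi_w$ with $w\in F$ divides $|X|$ by at least $2$.

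Apply these maps to $\rho_n$ for as long as $X\in U$. By \eqref{eq_drift} the total displacement is $O(s_n)$. The process stops, because $\det X\neq0$ does not change. We may therefore assume that $v\notin U$, so that $Q_v$ is indefinite.

Choose a standard presentation of $\pi_1(\Sigma)$ with relation $(ac)\,ba^{-1}b^{-1}\prod[a_j,b_j]=1$. Twisting $b$ about the disjoint curves $a$ and $ac$ shows that $(ac)^kba^{-k}$ is simple for all $k$. Conjugate so that $\rho_n(a)=\mathrm{diag}(\mu_n^{-1},\mu_n)$, with $\mu_n\to\mu>1$, and let $B_n$ be the upper right entry of $\rho_n(c)$. We have
$$a^{-k}(ac)^k=(a^{-(k-1)}ca^{k-1})\cdots(a^{-1}ca)\,c,\qquad\rho_n(a^{-j}ca^j)=u_{\mu_n^{2j}B_n}+O(s_n).$$
Choose $k_n=O(\log(1/s_n))$ such that $s_n\mu_n^{2k_n}$ converges to some $\theta\in(0,\infty)$. Then the image of $a^{-k_n}(ac)^{k_n}$ converges to $u_\tau$, where $\tau=\theta\,Q_v(0,1)/(\mu^2-1)$.

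Now replace $\rho_n$ by $\rho_n\circ\phi_w$ for a fixed $w$. This changes $\mu_n$ by $O(s_n)$, so the same $k_n$ and $\theta$ can be used. We get
$$\tau=\theta\,Q_v(w^{-1}(0,1))/(\mu^2-1).$$
By Hedlund's theorem these numbers are dense in $\RR$, and by admissibility $|\tr(u_\tau\rho_\infty(b))|\geq2$ for all of them. But this trace is a non-constant affine function of $\tau$, because $\rho_\infty(b)$ does not fix $\infty$. This is a contradiction.
\end{proof}

\subsection{Null pairs of pants}
Consider a pair of pants whose boundary loops $\gamma=cd$, $c$, $d$ have hyperbolic images. We call it \emph{null} if the product of the matrices of positive trace representing $c$ and $d$ has positive trace. Inverting the relation to $\gamma^{-1}=d^{-1}c^{-1}$ exchanges the roles of $c$ and $d$. Write
$$\gamma=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad c=\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad d=\begin{pmatrix}D\lambda&-B/\lambda\\-C\lambda&A/\lambda\end{pmatrix},$$
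with $\lambda>1$. The representation is irreducible if and only if $BC\neq0$, and
\begin{equation}\label{eq_tr}
\begin{aligned}
2\tr d&=\tr\gamma\,\tr c+(\lambda-\lambda^{-1})(D-A),\\
2\tr c&=\tr\gamma\,\tr d+(\lambda-\lambda^{-1})(A/\lambda-D\lambda).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem_pants}
Consider a null pair of pants, in the above notation.
\begin{enumerate}
\item Suppose that $\gamma$ is its longest boundary curve and that $\ell=\ell(\gamma)$ is small. Then $c$ and $d$ are $1+O(\ell)$ in a frame at some point of the axis of $\gamma$.
\item Suppose moreover that the representation is irreducible. Then each of the two open arcs bounded by the fixed points of $\gamma$ contains a fixed point of $c$ or of $d$. If it contains one of $c$, there is a point $z$ on that side of the axis with $\delta_\gamma(z)=1$ and $\delta_c(z)=O(\ell)$.
\item Suppose instead that $p_c<0$ on $[0,\infty)$ and that $c$ does not fix $\infty$. Then $d$ is the longest boundary curve, and it has no fixed point in $[0,\infty]$.
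\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $A(\lambda-\lambda^{-1})=\lambda\tr c-\tr d$, and both traces are $2+O(\ell^2)$. Hence $A$ and $D$ are $1+O(\ell)$, and
$$4BC=(A+D)^2-4-(A-D)^2=O(\ell^2).$$
After conjugating by a diagonal matrix, both $B$ and $C$ are $O(\ell)$.

(2) If $BC>0$, the roots of $p_c$ have opposite signs. Suppose $BC<0$. As $\gamma$ is longest, \eqref{eq_tr} gives $A-D>0$ and $D\lambda-A/\lambda>0$. So both roots of $p_c$ have the sign of $C$, and both roots of $p_d$ have the sign of $-C$. This proves the first assertion.

Let $x,x'$ be the roots of $p_c$. Take $z$ with $\re z=x$ and $\delta_\gamma(z)=1$, so that $\im z=O(\ell|x|)$. Then
$$\delta_c(z)=|C||z-x'|\leq|C||x-x'|+O(\ell)|Cx|.$$
Both $|C||x-x'|$ and $|Cx|$ are $O(\ell)$, by the formula for the roots.

(3) Both roots of $p_c$ are negative, so $B<0<C$ and $A<D$. By \eqref{eq_tr}, $\tr d$ exceeds $\tr\gamma$ and $\tr c$. Moreover all three coefficients of $p_d$ are positive.
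\end{proof}

\begin{lemma}\label{lem_four}
Let $\rho_n$ be totally hyperbolic representations of the group of a four-holed sphere, converging to the trivial representation. Then $\rho_n$ is reducible for large $n$.
\end{lemma}
\begin{proof}
Take standard generators with $hh'kk'=1$. Let $\gamma=hh'$, $\ell=\ell(\gamma)$, and consider $F(t)=\tr(h\gamma^tk\gamma^{-t})$. For integer $t$ this is the trace of a simple curve, and the same holds with $h'$ in place of $h$. We have $F(0)\to2$ and $F'(0),F''(0)\to0$.

In a basis in which $\gamma$ is diagonal and expanding,
$$F(t)=M+B_hC_ke^{-\ell t}+C_hB_ke^{\ell t}$$
for a constant $M$. It follows that $\ell^2M=\ell^2F(0)-F''(0)$ tends to $0$, and that $F'^2-\ell^2F^2+2\ell^2MF$ is independent of $t$ and tends to $0$. So $F'=o(1)$ wherever $|F|\leq2$. If $F$ tended to $-\infty$ at either end, it would cross $[-2,2]$ slowly, and it would take a value in this interval at an integer. This is impossible, so neither of the products $B_hC_k$, $C_hB_k$ is negative. Replacing $h$ by $h'$ changes both signs, so both products vanish.

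Hence either $\rho_n$ is reducible, or one of the groups $\langle h,h'\rangle$, $\langle k,k'\rangle$ is diagonal and the other is irreducible. In the latter case $\langle h',k\rangle$ and $\langle k',h\rangle$ are both irreducible. This contradicts the same alternative, applied to the curve $h'k$ in place of $\gamma$.
\end{proof}

\section{Totally hyperbolic representations}\label{sec_main}

The purpose of this section is to prove the main theorem. We assume, for a contradiction, that some totally hyperbolic representation of $\pi_1(S)$ is not Fuchsian.

\subsection{Extremal configurations}
\begin{definition}
A \emph{configuration} is a multicurve $\Lambda\subset S$, possibly empty, together with a branched structure on each component of $S\setminus\Lambda$, called a \emph{piece}. We require that there be totally hyperbolic representations $\rho_n$ of $\pi_1(S)$ whose restrictions to each component converge, up to conjugation, to the holonomy of the piece. A configuration is \emph{deficient} if its total area is less than $2\pi|\chi(S)|$.
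\end{definition}

\begin{remark}\label{rmk_replace}
A piece may be replaced by any structure with the same holonomy. Its marking may also be changed, since a mapping class of a component extends to $S$ without affecting the other components. Suppose finally that one piece varies in a sequence while the others stay fixed. By a diagonal argument, the limit given by Lemma \ref{lem_limit} forms a configuration together with the fixed pieces.
\end{remark}

\begin{lemma}
Deficient configurations exist.
\end{lemma}
\begin{proof}
Let $\rho$ be totally hyperbolic and not Fuchsian. It fixes no point of $\partial\HH$, because the boundary of a handle is a commutator with hyperbolic image. So every point $X$ of Teichm\"uller space carries an equivariant harmonic map \cite{Do87,Co88}, which minimizes the energy. Let $E(X)$ be its energy. The function $E$ is continuous, and by Theorem \ref{thm_dom} there is $X_0$ with $E(X_0)<2\pi|\chi(S)|$.

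Apply Ekeland's principle \cite{Ek74} to the complete Teichm\"uller metric. It gives points $X_n$ with $E(X_n)\leq E(X_0)$ and $E(X)\geq E(X_n)-d(X,X_n)/n$ for all $X$. Keep the harmonic map of $X_n$ fixed and vary the complex structure. The first variation formula shows that its Hopf differential is $O(1/n)$ in $L^1$. Now apply Lemma \ref{lem_limit}.
\end{proof}

Let $m$ be the largest number of curves in a deficient configuration. Among the deficient configurations with $m$ curves, let $2\pi(|\chi(S)|-r)$ be the least area, so that $r\geq1$. We call a configuration \emph{extremal} if it has $m$ curves and this area.

\begin{proposition}\label{prop_pieces}
In a deficient configuration with $m$ curves, every piece is either Fuchsian or a trivial pair of pants.
\end{proposition}
\begin{proof}
A trivial piece is a pair of pants, since otherwise we could cut it further. Let $\Sigma$ be a non-trivial piece which is not Fuchsian, so that $|\chi(\Sigma)|\geq2$. We exclude three cases in turn, each for all deficient configurations with $m$ curves.

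Suppose that $\Sigma$ has a removable puncture and at least one other puncture. Slide the first towards the second. The holonomy and the area do not change, but the complex structure leaves every compact set of moduli space. By Remark \ref{rmk_replace} we get a deficient configuration with more than $m$ curves, which is impossible.

Suppose that $\Sigma=S$, or that $\Sigma$ has a single puncture, which is removable. Consider all the holomorphic structures of this kind and of the same area which can replace the piece, and fill in the puncture if there is one. The resulting family on a closed surface is saturated. It is compact, by the maximality of $m$ and Remark \ref{rmk_punct}. By Theorem \ref{thm_closed} its members have no branch points. If $\Sigma=S$, this contradicts deficiency. Otherwise it contradicts Proposition \ref{prop_push}(2).

It remains to consider the case in which all the punctures are cusps and there is a branch point. The holomorphic structures of this kind and of the same area which can replace the piece form a saturated family. No curve is pinched along a sequence in this family, by the maximality of $m$. The limit is not trivial and has no removable puncture, by the previous cases. So by Remark \ref{rmk_punct} it belongs to the family. The family is therefore compact, contradicting Lemma \ref{lem_cusp}.
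\end{proof}

\subsection{Collapsed pairs of pants}
We now describe extremal configurations before passing to the limit.

\begin{definition}
A \emph{decomposition} is a totally hyperbolic representation of $\pi_1(S)$ together with a multicurve of $m$ curves, with the following properties. Exactly $r$ complementary components are null pairs of pants. On each of the others the representation is the holonomy of a hyperbolic metric with geodesic boundary, for one of the two orientations; we call these components Fuchsian. We denote by $L$ the largest translation length of a curve of the multicurve.
\end{definition}

By Proposition \ref{prop_pieces}, the representations approximating an extremal configuration eventually form decompositions, with $L\to0$. Here we use the standard fact that a representation which is near the holonomy of a Fuchsian structure, and has hyperbolic peripheral elements, is the holonomy of a metric with geodesic boundary.

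Conversely, a sequence of decompositions with $L\to0$ subconverges, after changes of marking, to an extremal configuration. Indeed the null pairs of pants become trivial by Lemma \ref{lem_pants}(1). The Fuchsian components subconverge to surfaces with cusps, and no further curve is pinched, by the maximality of $m$.

\begin{lemma}\label{lem_neighbor}
In a sequence of decompositions with $L\to0$, let $R$ be a planar surface obtained by gluing some null pairs of pants along a tree of curves. Assume that $R$ is a single pair of pants, or that the representations are reducible on $R$. Let $\gamma$ be the longest boundary curve of $R$. Then, for large $n$, the component across $\gamma$ is either Fuchsian, or a null pair of pants $P'$ not in $R$ such that the representation is reducible on $R\cup_\gamma P'$.
\end{lemma}
\begin{proof}
Write $\gamma=c_1\cdots c_l$ in standard generators, and put $\ell=\ell(\gamma)$. Each $c_j$ determines a pair of pants $P_j\subset R$ with boundary $\gamma$, $c_j$, $c_j^{-1}\gamma$. All the $c_j$ are $1+O(\ell)$ in a frame at some point $x$ of the axis of $\gamma$. For a single pair of pants this is Lemma \ref{lem_pants}(1). In the reducible case, make $\gamma$ diagonal and the $c_j$ upper triangular, and take $x$ close enough to $\infty$.

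Suppose that $\gamma$ is glued to some $c_j$. Then $P_j$ closes up to a one-holed torus, whose commutator $c_j^{-1}\gamma$ has trace tending to $2$. This contradicts Theorem \ref{thm_handle}.

Suppose that $\gamma$ is glued to a null pair of pants $P'$ not in $R$. Its generators tend to $1$ in frames at some points $x'$, so $\delta_\gamma(x')\to0$. Twisting about $\gamma$ replaces $x'$ by $\gamma^kx'$, so we may assume that the projection of $x'$ to the axis is within $\ell$ of $x$. Then $\ell e^{d(x,x')}=O(\delta_\gamma(x'))$, and the $c_j$ also tend to $1$ in the frames at $x'$. By Lemma \ref{lem_four} every $P_j\cup_\gamma P'$ is reducible.

This concludes the proof if $R$ is a pair of pants, or if all the $c_j$ are diagonal. Otherwise some $P_j$ fixes only the point $\infty$, and so $P'$ fixes $\infty$ too.
\end{proof}

\begin{definition}
A \emph{state} is a decomposition together with the following data:
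\begin{itemize}
\item a null pair of pants $P$, with boundary loops $\gamma=cd$, $c$, $d$, such that the component $Y$ across $\gamma$ is Fuchsian;
\item a point $z$ with $\delta_\gamma(z)=1$, on the side of the axis of $\gamma$ which contains the convex core of $Y$.
\end{itemize}
Its \emph{size} is $s=\delta_c(z)$. Notice that $s\geq\ell(c)>0$.
\end{definition}

\begin{remark}\label{rmk_frames}
Take a sequence of states with $L\to0$, and frames at $z$. After passing to a subsequence and changing the marking of $Y$, the representations converge on $\pi_1(Y)$, in these frames, to the holonomy of a Fuchsian structure. Indeed they converge in some frames, based at points of the same equidistant curve $\{\delta_\gamma=1\}$. This curve has bounded length modulo $\gamma$, and we may twist about $\gamma$.

We can choose the frames so that $\gamma\to u_1$. If moreover $s\to0$, then $c\to1$ and $d\to u_1$, and Proposition \ref{prop_push}(1) applies to $\Sigma=Y\cup_\gamma P$.
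\end{remark}

\begin{proposition}\label{prop_red}
There are decompositions with arbitrarily small $L$ in which some null pair of pants is reducible.
\end{proposition}
\begin{proof}
Suppose that all null pairs of pants are irreducible when $L$ is small. By Lemma \ref{lem_neighbor}, the component across the longest boundary curve of such a pair of pants is Fuchsian. By Lemma \ref{lem_pants}(2) there is a sequence of states with $L\to0$ and $s\to0$.

\emph{Step 1: we make the size almost minimal.} Let $\varepsilon_n$ be the value of $L+s^{1/3}$ for the $n$-th state. Among the states with the same value of $\ell(c)$ and with $L+s^{1/3}\leq\varepsilon_n$, the size has a positive infimum. Replace the $n$-th state by one of these whose size is at most twice the infimum. Since $\sqrt s=o(s^{1/3})$, the new sequence has the following property:
\begin{itemize}
\item[$(*)$] along no subsequence are there states with the same $\ell(c)$, with $s'\leq s/4$ and with $L'\leq L+O(\sqrt s)$.
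\end{itemize}

\emph{Step 2: we bring $c$ next to the right cusp.} By Remark \ref{rmk_frames}, the representations converge on $\Sigma=Y\cup_\gamma P$ to some $\rho_\infty$, whose image is a lattice $\Gamma$. Moreover $c=1+s(v+o(1))$, with $v$ conjugate to $-N$.

Fix $w\in\Gamma$, and precompose with $\phi_w$, extended to $S$ by the identity. Outside $\Sigma$ nothing changes, and on $\Sigma$ the limit is the same. So for large $n$ we again have a decomposition. The only length which changes is that of $\gamma$. Since $\tr\gamma=\tr d+O(s)$, it is at most $L+O(\sqrt s)$. Adjusting $z$ by $o(1)$, we get a state of size $s\,(|p_{wvw^{-1}}(i)|+o(1))$.

By $(*)$, the $\Gamma$-conjugates of $v$ do not accumulate at $0$. So the fixed point of $v$ is not a conical limit point of $\Gamma$, and it is therefore a parabolic fixed point.

Choose a loop $d'$ around the corresponding puncture of $\Sigma$, oriented like $c$, such that $c$, $d'$ and $cd'$ bound a pair of pants. After one push, $v$ and $\rho_\infty(d')$ have the same fixed point. Replace $\gamma$ by $cd'$ in the multicurve. For the same reasons as before we get a state, with $L$ increased by $O(\sqrt s)$ at most and with size comparable to $s$. Returning to the old notation, we now have states such that, in frames at $z$,
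\begin{equation}\label{eq_state}
\gamma\to u_1,\qquad d\to u_1,\qquad c=1-s(N+o(1)).
\end{equation}
By $(*)$, along no subsequence do the same decompositions carry states with the same curve $c$ and with size $o(s)$.

\emph{Step 3: we follow the axis of $c$.} Let $h$ be $\gamma$ or $d$, and suppose that $c$ has a fixed point in one of the two open arcs bounded by the fixed points of $h$. We claim that on that side of the axis of $h$ there is a point $z'$ with $\delta_h(z')=1$ and $\delta_c(z')=o(s)$.

By \eqref{eq_state}, $\ell(c)=o(s)$ and both fixed points of $c$ tend to $\infty$. Consider the path which goes from $z=i$ perpendicularly to the axis of $c$, and then follows this axis to the given fixed point. At time $T$ on this path we have $\delta_c\leq2e^{-T}s+o(s)$. On compact sets the path converges to the vertical ray. Hence $\delta_h<1$ from time $1$ until a time which tends to infinity with $n$. On the other hand $\delta_h$ tends to infinity at the end of the path. The last point of the path with $\delta_h=1$ is the required $z'$.

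\emph{Step 4: the contradiction.} The fixed points of $\gamma$ and $d$ tend to $\infty$. For each of these two elements, call \emph{near} the arc which contains $0$; it is the arc on the side of $z$. By Steps 2 and 3, $c$ has no fixed point in the near arc of $\gamma$. By irreducibility it does not fix the endpoints of this arc. By \eqref{eq_state} the ratio $Q_c/Q_\gamma$ is negative at $0$, hence on the whole arc.

This ratio is invariant under all isometries, so we can apply Lemma \ref{lem_pants}(3). It shows that $d$ is the longest boundary curve of $P$, and that the near arc of $d$ contains both fixed points of $\gamma$. By Lemma \ref{lem_pants}(2), the other arc of $d$ contains a fixed point of $c$. By Lemma \ref{lem_neighbor}, the component $Y'$ across $d$ is Fuchsian.

Write $d=c^{-1}\gamma$. If the core of $Y'$ is not on the near side of the axis of $d$, then Step 3 gives a state of size $o(s)$, contradicting Step 2. If it is on the near side, a point $z'\to i$ with $\delta_d(z')=1$ defines a state in which $c^{-1}=1+s(N+o(1))$ and $\gamma\to u_1$. By Remark \ref{rmk_frames}, this contradicts Proposition \ref{prop_push}(1) for $Y'\cup_dP$.
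\end{proof}

\begin{proposition}\label{prop_split}
There is a configuration with $m-1$ curves and area $2\pi(|\chi(S)|-r)$, one of whose pieces is a splitting of a Fuchsian structure.
\end{proposition}
\begin{proof}
Among all sequences of decompositions with $L\to0$, take a reducible planar surface $R$ as in Lemma \ref{lem_neighbor} with as many pairs of pants as possible. It exists by Proposition \ref{prop_red}. By maximality, the component $Y$ across its longest boundary curve $\gamma=c_1\cdots c_l$ is Fuchsian.

Normalize so that $\gamma(z)=e^az$ and $c_j(z)=e^{a_j}z+b_j$. Then $\sum a_j=a$ and $|a_j|\leq|a|$. Choose $j$ with $t_n=a_j/a>0$, and put $c=c_j$ and $d=c^{-1}\gamma$. Since $d$ is simple, it is hyperbolic, and so $t_n<1$. Extend the pair of pants $P$ bounded by $\gamma,c,d$ to a new pants decomposition of $R$. Its pairs of pants are null and its curves have length $O(|a|)$, so we still have decompositions with $L\to0$.

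Take $z$ on the side of $Y$, with $\delta_\gamma(z)=1$, so far towards $\infty$ that $b_j/\im z=o(t_n(1-t_n))$. Let $t=\lim t_n$. In frames at $z$ in which $\gamma\to u_1$, we have $c\to u_t$ and $d\to u_{1-t}$. If $t=0$ then $c=1+t_n(N+o(1))$, and if $t=1$ then $d=1+(1-t_n)(N+o(1))$. Both cases are excluded by Remark \ref{rmk_frames} and Proposition \ref{prop_push}(1).

So $0<t<1$, and the representations converge on $Y\cup_\gamma P$ to the holonomy of a splitting, as in Example \ref{ex_split}. Use this splitting as a single piece, and keep the limits of the other components.
\end{proof}

\subsection{Logarithmic potentials}
Let $\Sigma$ be the split piece given by Proposition \ref{prop_split}; it has at least two punctures. Let $\K$ be the set of holomorphic structures which can replace it, have only cusps, and have exactly one branch point, which is simple. This family is non-empty and saturated. We first describe how it can degenerate.

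\begin{lemma}\label{lem_ends}
There is $\tau>0$ with the following property. Every sequence in $\K$ has a subsequence which, after changes of marking, either converges in $\K$ or behaves as follows. A single curve is pinched. It cuts off a disk with two punctures, and the limit on the other side is Fuchsian. Inside the disk, the $n$-th structure is a cusp split at a height $y_n\to\infty$, with a parameter $t_n\to t\in[\tau,1-\tau]$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem_limit}. The limit is a deficient configuration of area at most $2\pi(|\chi(S)|-r)$, so at most one curve is pinched.

Suppose that no curve is pinched. The limit is not trivial, since cutting it would give a configuration with at least $m$ curves and smaller area. If it has only cusps, it lies in $\K$ by Remark \ref{rmk_punct}. Suppose that it has a removable puncture $c$. Sliding this puncture into another one pinches a curve and does not increase the area. So the limit has area exactly $2\pi(|\chi(\Sigma)|-1)$, and filling in $c$ gives a Fuchsian structure. But the holonomies of $c$ along the sequence are positive parabolics, contradicting Proposition \ref{prop_push}(1).

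Suppose that one curve $\gamma$ is pinched. The limit is then extremal. By Proposition \ref{prop_pieces} and the value of the area, $\gamma$ separates a Fuchsian piece $Y$ from a trivial pair of pants containing two punctures $c,d$. Along the sequence, $c$ and $d$ are positive parabolics, and $\tr(cd)\to2$. Since $cd=\gamma$ is not elliptic, they have the same fixed point for large $n$. So we can normalize the sequence converging on $Y$ so that $\gamma=u_1$, $c=u_{t_n}$ and $d=u_{1-t_n}$, with $0<t_n<1$.

Fix a horocycle of height $y_0$ in the cusp $\gamma$ of $Y$. For large $n$ a nearby curve $\{\im f_n=y_0\}$ bounds a disk containing $c$ and $d$. On this disk $df_n$ is a meromorphic form with two simple poles. It is real and non-zero along the boundary, so it has exactly one zero, at some height $y_n$. For the flat metric $|df_n|$, the disk is thus a cylinder of circumference $1$ up to height $y_n$, followed by two half-infinite cylinders of circumferences $t_n$ and $1-t_n$. This is a splitting. Moreover $y_n\to\infty$, because the limit has no branch point.

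By Proposition \ref{prop_push}(1), $t=\lim t_n$ is neither $0$ nor $1$. Suppose that there are limits $(Y^{(j)},t^{(j)})$ of this kind with $t^{(j)}\to0$. By extremality the structures $Y^{(j)}$ subconverge, after changes of marking, to a Fuchsian structure. The holonomies of their splittings with parameters $t^{(j)}$ are admissible, and they contradict Proposition \ref{prop_push}(1). By the symmetry between $c$ and $d$, this gives $\tau$.
\end{proof}

We can now conclude.

\begin{theorem}\label{thm_main}
Every totally hyperbolic representation of $\pi_1(S)$ is Fuchsian.
\end{theorem}
\begin{proof}
We derive a contradiction from the existence of $\K$. Number the punctures of $\Sigma$ from $1$ to $l$. Fix $M>1/\tau$, and put $q_j=M^j$ for $j<l$ and $q_l=-\sum_{j<l}q_j$. For $j\neq k$, the ratio $q_j/q_k$ lies outside $[\tau,1/\tau]$. Hence
\begin{equation}\label{eq_charges}
(1-t)q_j-tq_k\neq0\qquad\text{for all }j\neq k\text{ and }t\in[\tau,1-\tau].
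\end{equation}

Let $\sigma\in\K$. Denote by $y^j$ the height function of the $j$-th cusp, and by $\Sigma_T$ the surface truncated at height $T$ in every cusp. Since $\sum q_j=0$, there is a harmonic function $u$, unique up to a constant, such that $u=q_jy^j+b_j+o(1)$ in the $j$-th cusp, for some constants $b_j$.

Consider continuous functions $v$ of locally finite energy such that $v-u$ extends harmonically across the punctures. Let $\bar v_j(T)$ be the mean of $v$ on $\{y^j=T\}$, and define
$$\mathcal E(v)=\lim_{T\to\infty}\left(\int_{\Sigma_T}|dv|^2-2\sum_jq_j\bar v_j(T)+T\sum_jq_j^2\right).$$
Green's formula gives
\begin{equation}\label{eq_green}
\mathcal E(v)=\mathcal E(u)+\int_\Sigma|d(v-u)|^2,\qquad\mathcal E(u)=-\sum_jq_jb_j.
\end{equation}
Put $W(\sigma)=\mathcal E(u)$. This function does not depend on the marking, and it is continuous on $\K$ by Remark \ref{rmk_punct}.

We claim that $W\to+\infty$ along the degenerating sequences of Lemma \ref{lem_ends}. Let $j,k$ be the two punctures in the disk. Cut $\Sigma_T$ along horocycles into the following parts:
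\begin{itemize}
\item a compact core, which converges to a compact part of $Y$;
\item the pair of pants between heights $y_n-1$ and $y_n+1$ in the disk;
\item flat cylinders.
\end{itemize}
For each part $\Omega$ consider the quantity
$$\int_\Omega|du|^2-2\sum_\beta F_\beta\,\bar u_\beta.$$
Here $\beta$ runs over the boundary circles of $\Omega$, $F_\beta$ is the outward flux of $u$ through $\beta$, and $\bar u_\beta$ is the mean of $u$ on $\beta$. The fluxes are fixed sums of the $\pm q_j$, and they add up to zero on each part. The sum of these quantities is $\int_{\Sigma_T}|du|^2-2\sum q_j\bar u_j(T)$.

The core and the pair of pants vary in compact families. So their contributions are bounded below, by the Poincar\'e and trace inequalities. A cylinder of modulus $H$ and flux $F$ contributes at least $-F^2H$, by the Cauchy--Schwarz inequality. Up to $O(1)$, the cylinder below the branch point has modulus $y_n$, the two cylinders above it have moduli $T-y_n/t_n$ and $T-y_n/(1-t_n)$, and the others have modulus $T$. Therefore
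$$W\geq y_n\left(\frac{q_j^2}{t_n}+\frac{q_k^2}{1-t_n}-(q_j+q_k)^2\right)-O(1)=y_n\frac{((1-t_n)q_j-t_nq_k)^2}{t_n(1-t_n)}-O(1).$$
By \eqref{eq_charges} this tends to $+\infty$, which proves the claim.

It follows that $W$ attains its minimum on a non-empty compact family $\K_0\subset\K$. Let $\sigma\in\K_0$, and apply Lemma \ref{lem_move} to $u$ at the branch point. In case (2) we get a structure in $\K$ carrying a non-harmonic function $v$ with $\mathcal E(v)=W(\sigma)$. By \eqref{eq_green} this structure has a smaller value of $W$, which is impossible. So we are in case (1), and every movement preserves $W$. Hence $\K_0$ is saturated, contradicting Lemma \ref{lem_cusp}.
\end{proof}

\begin{remark}
A cocompact Fuchsian group has no parabolics. So Theorem \ref{thm_main} shows that a non-injective homomorphism from $\pi_1(S)$ to such a group sends a simple curve to an element of finite order. This recovers Gabai's theorem \cite{Ga85} for closed hyperbolic targets, and the cocompact case of \cite{SL23}.
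\end{remark}

\section{The action of the mapping class group}\label{sec_mcg}

March\'e and Wolff proved the following in \cite[Theorem 1.6]{MW16}. If $|e|<2g-2$ and $(g,e)\neq(2,0)$, the mapping class group acts ergodically, for the symplectic measure, on the set of classes in $\mathcal X_e$ which send some simple curve to a non-hyperbolic element. By Theorem \ref{thm_main} this set is all of $\mathcal X_e$, and we obtain Goldman's conjecture.

\begin{corollary}\label{cor_erg}
If $|e|<2g-2$ and $(g,e)\neq(2,0)$, the mapping class group acts ergodically on $\mathcal X_e$.
\end{corollary}

To pass to individual orbits we use twist flows along elliptic curves, following the method of \cite[\S 6]{MW16}.

\begin{theorem}\label{thm_dense}
Let $g\geq3$, and let $\rho$ be a non-Fuchsian representation which sends every simple curve to a hyperbolic element or to an elliptic element of infinite order. Then $\rho$ is non-elementary, and its orbit is dense in $\mathcal X_{e(\rho)}$.
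\end{theorem}
\begin{proof}
The commutator of every handle has trace different from $2$, so $\rho$ fixes no point of $\HH\cup\partial\HH$. It cannot exchange the endpoints of an invariant geodesic either, since no simple generator has order two. Thus $\rho$ is non-elementary. By Theorem \ref{thm_main} some simple curve $\gamma$ is elliptic.

\emph{Step 1: some non-separating curve is elliptic.} Suppose not. Then $\gamma$ separates, and one of its sides contains two disjoint handles. Take the base point on $\gamma$, and let $o\in\HH$ be the fixed point of $\gamma$. Let $b$ be a non-separating curve in the first handle. Join the base point to the second handle by an embedded arc which crosses $b$ once.

The two generators of the second handle do not commute, so one of them, $h$, does not preserve the axis of $b$. Twisting about $b$ turns $h$ into the simple loops $h_k=b^khb^{-k}$. These all have the same length, and their axes have unbounded distance from $o$.

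Let $h'$ be a non-separating simple loop on the other side of $\gamma$, oriented so that the curves $h_k\gamma^jh'\gamma^{-j}$ are simple. They are non-separating. Put $\lambda=\ell(h)/2$ and $\lambda'=\ell(h')/2$, and let $x_k,x'$ be the signed distances from $o$ to the axes of $h_k$ and $h'$. As $h'$ is rotated about $o$, the number $\frac12\tr(h_kh')$ ranges over the interval with endpoints
$$\cosh\lambda\cosh\lambda'\pm\sinh\lambda\sinh\lambda'\cosh(x_k\mp x').$$
For a suitable $k$ this interval contains $[-1,1]$. The powers of $\gamma$ are dense among the rotations about $o$, so one of our curves is elliptic, a contradiction.

\emph{Step 2: the traces of elliptic simple curves give local coordinates.} Lift the generators locally to $\mathrm{SL}_2\RR$, so that traces become analytic functions near $[\rho]$. Let $E$ be the subspace of the cotangent space spanned by the differentials of the traces of the elliptic simple curves.

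Let $a$ be a non-separating elliptic curve, with $\tr a=2\cos\theta$, and let $b$ be a simple curve meeting it once. The curves $a^kb$ are simple, and
$$\tr(a^kb)=P\cos k\theta+P'\sin k\theta,$$
where $P=\tr b$ and $P'$ are analytic. They are elliptic whenever $k\theta$ lies in a certain open interval modulo $2\pi$. Since $\theta/\pi$ is irrational and $d\theta\in E$, two suitable values of $k$ show that $d\tr b\in E$.

Now let $x$ be a non-separating simple curve disjoint from $a$. Choose $b$ meeting both $a$ and $x$ once. Some $a^kb$ is elliptic and meets $x$ once, so $d\tr x\in E$ by the previous paragraph. Thus $d\tr x\in E$ for every non-separating simple curve $x$ meeting $a$ at most once.

Complete $a$ to standard generators, with $a,b$ in the first handle and the base point on its boundary. Let $y\in\{a,b,ab\}$, and let $x$ be a generator in another handle. One of $yx^{\pm1}$ is a non-separating simple curve meeting $a$ at most once. The identity $\tr(yx)+\tr(yx^{-1})=\tr y\,\tr x$ then gives $d\tr(yx)\in E$.

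Consider a tangent vector annihilated by $E$. It fixes the traces of $a,b,ab$ to first order. Since $\tr[a,b]\neq2$, we may assume after conjugation that it fixes the matrices $a$ and $b$. For the same reason $1,a,b,ab$ form a basis of the space of $2\times2$ matrices, so it fixes each $x$ as well. Hence $E$ is the whole cotangent space.

\emph{Step 3: the orbit closure has interior.} Choose elliptic simple curves $\gamma_1,\dots,\gamma_{6g-6}$ whose traces are local coordinates at $[\rho]$. Let $\Phi^j$ be the Hamiltonian flow of the rotation angle of $\gamma_j$. By \cite{Go86} it is a periodic twist flow, and the Dehn twist about $\gamma_j$ rotates each of its orbits by that angle. So if $\gamma_j$ has infinite order at a point, the orbit closure of that point contains its $\Phi^j$-orbit.

The map
$$t\mapsto\Phi^{6g-6}_{t_{6g-6}}\circ\cdots\circ\Phi^1_{t_1}[\rho]$$
is an analytic diffeomorphism near $t=0$. The angle of $\gamma_j$ at $\Phi^{j-1}_{t_{j-1}}\circ\cdots\circ\Phi^1_{t_1}[\rho]$ is analytic in $t$, and at $t=0$ it is an irrational multiple of $\pi$. So it is an irrational multiple of $\pi$ for almost every $t$. It follows that the closure of the orbit of $[\rho]$ contains a neighborhood of $[\rho]$.

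The interior of this closure is thus a non-empty invariant open set. By Corollary \ref{cor_erg} it has full measure, so it is dense.
\end{proof}

In particular, for $g\geq3$ and $|e|<2g-2$, every proper closed invariant subset of $\mathcal X_e$ lies in the countable union of the hypersurfaces $\{\tr^2\gamma=4\cos^2(\pi q)\}$, with $\gamma$ simple and $q$ rational. Our argument does not describe the orbits inside these hypersurfaces, and so it answers only in part the following question, raised by Bouilly and Faraco in \cite{BF21}.

\begin{question}
For $g\geq3$, does every representation with dense image have a dense orbit in $\mathcal X_e$?
\end{question}

\end{document}
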